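\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\title[Quasiregular mappings on metric manifolds]{Quasiconformal and quasiregular mappings on metric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\Nloc}{N^{1,n}_{\mathrm{loc}}}
\newcommand{\Lloc}{L_{\mathrm{loc}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\FDA}{FDA}
\DeclareMathOperator{\FDP}{FDP}

\begin{document}

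\begin{abstract}
We study mappings $f\colon X\to\R^n$, where $X$ is an $n$-manifold with any metric of locally finite Hausdorff $n$-measure. We prove in every dimension that the analytic, geometric and path definitions of quasiconformality are equivalent and pass to the inverse. No Ahlfors regularity or Poincar\'e inequality is assumed. We also find the sharp form of Reshetnyak's theorem in this setting: a non-constant quasiregular map is discrete and open if and only if its mean local multiplicity on spheres of radius $r$ is $O((\log 1/r)^{1/(n-1)})$. For $n\geq3$ this condition can fail, and the exponent cannot be increased, even for Lipschitz maps on hypersurfaces of $\R^{n+1}$. In contrast, every quasiregular map from a closed metric manifold to $\Sp^n$ is a branched covering.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns mappings of controlled distortion from a metric manifold into euclidean space. A \emph{metric $n$-manifold}, $n\geq2$, is a metric space that is homeomorphic to a connected oriented $n$-manifold without boundary and has locally finite Hausdorff $n$-measure. Meier and Rajala \cite{MR24,MR25} proved that for $n=2$ these assumptions suffice for the basic theory: the natural definitions of quasiconformality agree, the inverse of a quasiconformal map into the plane is quasiconformal, and non-constant quasiregular maps are discrete and open. Their proofs use the uniformization of metric surfaces, which has no counterpart for $n\geq3$. We show that the first two statements hold in all dimensions. The third fails for every $n\geq 3$, and we determine when it holds.

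We begin with the definitions. All mappings in this paper are continuous. Let $X$ and $Y$ be metric $n$-manifolds. A map $f\colon X\to Y$ is \emph{sense-preserving} if $\deg(y,f,W)\geq1$ whenever $W\subset X$ is open and relatively compact and $y\in f(W)\setminus f(\partial W)$. A \emph{branched covering} is a sense-preserving map that is open and discrete. We write $N(y,f,A)$ for the number of points in $A\cap f^{-1}(y)$.

Let $f\in\Nloc(X,Y)$ be sense-preserving, with minimal weak upper gradient $\rho^u_f$ and maximal weak lower gradient $\rho^l_f$; see Section \ref{sec:sobolev}. Following \cite{MR25}, we say that $f$ has \emph{finite distortion along paths}, $f\in\FDP(X,Y)$, if $\rho^u_f=0$ almost everywhere on $\{\rho^l_f=0\}$. We say that $f$ has \emph{finite analytic distortion}, $f\in\FDA(X,Y)$, if the pull-back measure
\[
\nu_f(A)=\int_Y N(y,f,A)\,d\hm^n(y)
\]
is locally finite and $\rho_f^u=0$ almost everywhere on $\{J_f=0\}$. Here the \emph{Jacobian} $J_f$ is the Radon--Nikodym derivative of $\nu_f$ with respect to $\hm^n$. For branched coverings into $\R^n$ it agrees with the Jacobian used in \cite{MR24}, see Remark \ref{rmk:jac}. The corresponding distortion functions are
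\[
K_f=\frac{\rho^u_f}{\rho^l_f}\qquad\text{and}\qquad C_f=\frac{(\rho^u_f)^n}{J_f},
\]
with value $1$ where the denominator vanishes. A map $f\in\FDA(X,Y)$ is \emph{quasiregular} if $C_f\in L^\infty$.

Our first main theorem compares the two notions. Let $\omega_n$ be the volume of the unit ball in $\R^n$ and put $c_n=2\omega_{n-1}/\omega_n\in[1,n]$.

\begin{thm}\label{thm:main}
Let $X$ be a metric $n$-manifold and $f\in\Nloc(X,\R^n)$ a branched covering.
\begin{enumerate}
\item If $f\in\FDA(X,\R^n)$, then $f\in\FDP(X,\R^n)$ and
\[
K_f\leq c_n\,C_f\quad\text{almost everywhere.}
\]
\item If $f\in\FDP(X,\R^n)$ and $K_f\in\Lloc^p(X)$ for some $p>n-1-\frac1{n-1}$, then $f\in\FDA(X,\R^n)$ and
\[
C_f\leq \frac{n}{c_n}\,K_f^{n-1}\quad\text{almost everywhere.}
\]
If $f$ is locally Lipschitz, then $p>n-2$ suffices.
\end{enumerate}
\end{thm}

Both constants are optimal. The model for this statement is \cite[Theorem 1.1]{MR24}, which treats all sense-preserving maps when $n=2$ and $p=1$, and after which the authors ask whether integrability of $K_f$ is needed. For $n\geq3$ it is: Proposition \ref{prop:ex} shows that the threshold $n-2$ is sharp for Lipschitz homeomorphisms. For general Sobolev maps we do not decide the range $n-2\leq p\leq n-1-\frac1{n-1}$.

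A homeomorphism $f\in\Nloc(X,Y)$ is \emph{analytically quasiconformal} if it is quasiregular, and \emph{quasiconformal along paths} if $f\in\FDP(X,Y)$ and $K_f\in L^\infty$. A homeomorphism $f\colon X\to Y$ is \emph{geometrically quasiconformal} if there is $K\geq1$ such that $K^{-1}\Mod\Gamma\leq\Mod f(\Gamma)\leq K\Mod\Gamma$ for all curve families $\Gamma$. Here $\Mod$ is the $n$-modulus. We always orient $X$ so that the homeomorphism is sense-preserving.

\begin{corollary}\label{cor:qc}
For a homeomorphism $f$ from a metric $n$-manifold $X$ onto a domain in $\R^n$, the following conditions are equivalent, with constants depending only on each other and on $n$.
\begin{enumerate}
\item $f$ is analytically quasiconformal,
\item $f$ is quasiconformal along paths,
\item $\Mod\Gamma\leq K\Mod f(\Gamma)$ for some $K$ and all curve families $\Gamma$ in $X$,
\item $f$ is geometrically quasiconformal.
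\end{enumerate}
If they hold for $f$, then they hold for $f^{-1}$.
\end{corollary}

The equivalence of (1) and (3) is due to Williams \cite{Wil12} and holds in general metric measure spaces. The passage from (3) to the reverse modulus inequality was known between spaces of locally bounded geometry, that is, under Ahlfors regularity and a Poincar\'e inequality \cite{HK98,HKST01}, and on metric surfaces \cite{Raj17,MR24}. See \cite{BKR07} for the metric definition and \cite{OR09,GW16} for branched coverings. In Corollary \ref{cor:qc} nothing is assumed about the geometry of $X$.

We turn to maps that are not assumed to be discrete or open. Reshetnyak's theorem \cite{Res67} gives both properties for non-constant quasiregular maps of euclidean domains. It has been extended to generalized manifolds of controlled geometry, see \cite{HR02,Kirs16,Zho26}, and to all metric surfaces \cite{MR25}. For $E\subset X$, let $\overline N(y,r,E)$ be the mean value of $N(\cdot,f,E)$ on the sphere $S(y,r)\subset\R^n$.

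\begin{thm}\label{thm:resh}
Let $f\in\FDA(X,\R^n)$ be non-constant with $C_f\in\Lloc^{n-1}(X)$. Then $f$ is discrete and open if and only if, for all $y\in\R^n$ and all compact $E\subset X$, there is $M>0$ such that
\begin{equation}\label{eq:growth}
\overline N(y,r,E)\leq M\Big(\log\frac1r\Big)^{\frac1{n-1}}\quad\text{for almost every small } r>0.
\end{equation}
Whether or not \eqref{eq:growth} holds, $f$ is discrete and open outside a closed set whose image has measure zero.
\end{thm}

For $n=2$, condition \eqref{eq:growth} appears in \cite[Section 4]{MR25}, where it is shown to hold automatically. In higher dimensions it is a real restriction, and its exponent is sharp.

\begin{thm}\label{thm:counter}
Let $n\geq3$ and $a>\frac1{n-1}$. There are a metric $n$-manifold $X\subset\R^{n+1}$ of finite measure, which is the graph of a continuous function, and a Lipschitz quasiregular map $f\colon X\to\R^n$ such that $f^{-1}(0)$ is a line segment and
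\[
N(y,f,X)\leq M\Big(\log\frac1{|y|}\Big)^a\quad\text{for some } M \text{ and all } 0<|y|<1/e.
\]
\end{thm}

In euclidean domains, multiplicity conditions are used when the distortion is unbounded, see \cite{HM02,Raj11}, and counterexamples such as the one in \cite{HeR13} have unbounded distortion. In Theorem \ref{thm:counter} the distortion is bounded, and the failure is caused by the space.

For proper maps the degree bounds the multiplicity. This gives a global Reshetnyak theorem and a uniformization criterion in all dimensions.

\begin{corollary}\label{cor:proper}
Let $\Omega$ be a domain in $\R^n$ or $\Omega=\Sp^n$. Every proper quasiregular map $f\colon X\to\Omega$ is a branched covering. If $f$ has degree one, then it is a geometrically quasiconformal homeomorphism.
\end{corollary}

Finally, we obtain a higher-dimensional version of the Sto\"ilow factorization in \cite{MR24}. The construction is a variant of the pull-back factorization of Guo and Williams \cite{GW16}. What is new is that the first factor is always geometrically quasiconformal.

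\begin{thm}\label{thm:factor}
Every quasiregular branched covering $f\colon X\to\R^n$ factors as $f=g\circ v$, where $v\colon X\to Y$ is a geometrically quasiconformal homeomorphism onto a locally Ahlfors $n$-regular length space and $g\colon Y\to\R^n$ preserves the length of every curve. Moreover, Poletsky's inequality
\[
\Mod f(\Gamma)\leq c_n\|K_f\|_\infty^{n-1}\Mod\Gamma
\]
holds for every curve family $\Gamma$ in $X$.
\end{thm}

In place of uniformization we use a degree argument (Lemma \ref{lem:degree}), which transfers length estimates for preimages of lines from Lipschitz approximations to $f$. The combination of Lipschitz approximation and Eilenberg's inequality has been used for real-valued functions in \cite{EP22,EIR23,MN24}. Pushing a function forward by taking maxima over fibers is a classical device of Martio, Rickman and V\"ais\"al\"a, see \cite{Ric93}. As in \cite{MR24}, the main step towards Theorem \ref{thm:main} is to show that the upper gradient vanishes on a singular set. On surfaces, almost every curve is now known to have zero length in the singular set \cite{MR26}. For $n\geq3$ the corresponding statement fails, by Proposition \ref{prop:ex}.

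\section{Preliminaries}

\subsection{Basic definitions and notation}
Throughout, $(X,d)$ is a metric $n$-manifold and $\mu=\hm^n$ on $X$. This is a Radon measure which is positive on non-empty open sets. We write $|\cdot|_m$ for Lebesgue measure in $\R^m$, $[y,y']$ for the segment between two points, and $\ell(\gamma)$ for the length of a curve. The letter $C$ denotes constants that depend only on $n$, and $0\cdot\infty=0$. The upper integral $\int^*$ is countably subadditive and satisfies Fatou's lemma.

When a map $f\colon X\to\R^n$ is fixed, we write $\rho=\rho^u_f$ and $\nu=\nu_f$. By \cite[2.10.10]{Fed69}, $\nu$ is a Borel measure, and for Borel functions $G\geq0$,
\begin{equation}\label{eq:change}
\int_X G\,d\nu=\int_{\R^n}\sum_{x\in f^{-1}(y)}G(x)\,dy.
\end{equation}

\subsection{Modulus and metric Sobolev spaces}\label{sec:sobolev}
The general reference is \cite{HKST15}. The modulus $\Mod\Gamma$ is the infimum of $\int G^n\,d\mu$ over all \emph{admissible} $G$, that is, Borel functions $G\geq0$ with $\int_\gamma G\,ds\geq1$ for all locally rectifiable $\gamma\in\Gamma$. A family has modulus zero if and only if some $G\in L^n(X)$ has infinite integral on each of its locally rectifiable curves. ``Almost every curve'' refers to such families. It is enough to check admissibility on almost every curve.

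A Borel function $g\geq0$ is a \emph{weak upper gradient} of $f\colon X\to Y$ if $\ell(f\circ\gamma)\leq\int_\gamma g\,ds$ for almost every rectifiable $\gamma$. We write $f\in\Nloc(X,Y)$ if there is such a $g$ in $\Lloc^n(X)$. There is then an almost everywhere smallest one, $\rho^u_f$. A Borel function $0\leq g\leq\rho^u_f$ is a \emph{weak lower gradient} if $\ell(f\circ\gamma)\geq\int_\gamma g\,ds$ for almost every rectifiable $\gamma$.

By passing to subcurves and differentiating, both conditions can be stated as pointwise bounds for the speed of $f\circ\gamma$. In particular, weak lower gradients are closed under countable suprema, so there is an almost everywhere largest one, $\rho_f^l$; compare \cite[Section 7]{MR25}. Thus almost every rectifiable curve $\gamma$ is \emph{good}: when $\gamma$ is parametrized by arclength, $f\circ\gamma$ is absolutely continuous and
\begin{equation}\label{eq:good}
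\rho^l_f(\gamma(t))\leq|(f\circ\gamma)'|(t)\leq\rho^u_f(\gamma(t))\quad\text{for almost every } t.
\end{equation}

\begin{thm}[{\cite[Theorem 1.1]{Wil12}}]\label{thm:williams}
Let $f\colon X\to Y$ be a homeomorphism between metric $n$-manifolds. Then $\Mod\Gamma\leq K\Mod f(\Gamma)$ for all curve families $\Gamma$ if and only if $f\in\Nloc(X,Y)$ and $(\rho^u_f)^n\leq KJ_f$ almost everywhere.
\end{thm}

\subsection{Branched coverings}\label{sec:branched}
A sense-preserving map $f\colon X\to\R^n$ whose fibers contain no non-degenerate continua is discrete and open, by the Titus--Young theorem \cite{TY62}.

Let $f\colon X\to\R^n$ be a branched covering. A \emph{normal domain} is a relatively compact domain $U$ such that $V=f(U)$ is a ball and $f\colon U\to V$ is proper. We use the following facts from \cite[I.4 and II.3]{Ric93}.
\begin{enumerate}[label=(B\arabic*)]
\item For $x\in X$ and small $r>0$, the $x$-component $U(x,r)$ of $f^{-1}(B(f(x),r))$ is a normal domain with image $B(f(x),r)$, in which $x$ is the only preimage of $f(x)$. These sets shrink to $x$ as $r\to0$.
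\item The local index $i(x)$ is a positive integer. If $U$ is a normal domain, then the sum of $i$ over $U\cap f^{-1}(y)$ is the same for all $y\in V$. In particular, $N(\cdot,f,U)$ is bounded.
\item Every segment $[y,y']\subset V$ has a lift in $U$ starting at any given point of $U\cap f^{-1}(y)$.
\end{enumerate}
Let $A(U)$ be the set of $x\in U$ with $U\cap f^{-1}(f(x))=\{x\}$. It is closed in $U$ because $f$ is open. By (B2), $A(U(x,r))$ contains every point of $U(x,r)$ with index $i(x)$. Applying the Lindel\"of property to each set $\{i=k\}$ gives:
\begin{enumerate}[label=(B\arabic*),resume]
\item $X$ is covered by countably many sets $A(U)$ with $U$ a normal domain.
\end{enumerate}

\subsection{Lipschitz approximation and Eilenberg's inequality}
Let $\Lip F(x)$ be the infimum over $r>0$ of the Lipschitz constants of $F|_{B(x,r)}$. If $F$ is a Lipschitz map into $\R^m$, $E$ is a Borel set with $\hm^k(E)<\infty$, $m\leq k\leq n$, and $G\geq0$ is Borel, then
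\begin{equation}\label{eq:eil}
\int^*_{\R^m}\int_{E\cap F^{-1}(z)}G\,d\hm^{k-m}\,dz\leq C\int_E G\,(\Lip F)^m\,d\hm^k.
\end{equation}
This is Eilenberg's inequality \cite[2.10.25]{Fed69}, applied to countably many Borel pieces of $E$ on which the Lipschitz constant of $F$ is at most $\Lip F+\varepsilon$.

\begin{lemma}\label{lem:approx}
Let $f\in\Nloc(X,\R^m)$ and let $W\subset X$ be open and relatively compact. There are Lipschitz maps $f_k\colon\overline W\to\R^m$ and functions $e_k\geq0$ such that $f_k\to f$ uniformly, $e_k\to0$ in $L^n(W)$, and $\Lip f_k\leq m\rho^u_f+e_k$ in $W$.
\end{lemma}

\begin{proof}
We may assume $m=1$. We apply \cite[Theorem 1.1]{Eri23}, see also \cite{AGS13}, in the compact space $\overline W$. It gives Lipschitz functions $\varphi_j\to f$ in $L^n$ such that $\Lip\varphi_j$ converges in $L^n$ to the minimal weak upper gradient of $f|_{\overline W}$, which is at most $\rho_f^u$. Given $\varepsilon>0$, choose Lipschitz functions $\varphi^\pm$ on $\overline W$ with $\varepsilon<\pm(\varphi^\pm-f)<2\varepsilon$, and put
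\[
\tilde\varphi_j=\max\{\varphi^-,\min\{\varphi_j,\varphi^+\}\}.
\]
Then $|\tilde\varphi_j-f|\leq2\varepsilon$. On the open set $\{|\varphi_j-f|<\varepsilon\}$ we have $\tilde\varphi_j=\varphi_j$. The measure of its complement tends to zero, and there $\Lip\tilde\varphi_j$ exceeds $\Lip\varphi_j$ by at most a constant independent of $j$. Take $\varepsilon=1/k$ and then $j$ large.
\end{proof}

\begin{lemma}\label{lem:const}
If $u\in\Nloc(X,\R)$ and $\rho^u_u=0$ almost everywhere, then $u$ is constant.
\end{lemma}

\begin{proof}
Otherwise $u$ is non-constant on a coordinate ball. A thin box in this ball gives a topological cube $Q$ with faces $F_i^\pm$, and numbers $c<c'$, such that $u<c$ on $F_1^-$ and $u>c'$ on $F_1^+$. For $i\geq2$ let $\varphi_i=\dist(\cdot,F_i^-)$, and choose $\delta>0$ with $\varphi_i\geq\delta$ on $F_i^+$. Approximate $u$ near $Q$ by functions $u_k$ as in Lemma \ref{lem:approx}. For $\varepsilon>0$ and large $k$, the Poincar\'e--Miranda theorem shows that the image of $Q$ under $(u_k,\varepsilon\varphi_2,\dots,\varepsilon\varphi_n)$ contains $[c,c']\times[0,\varepsilon\delta]^{n-1}$. By \eqref{eq:eil},
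\[
(c'-c)(\varepsilon\delta)^{n-1}\leq C\int_Q(e_k+n\varepsilon)^n\,d\mu.
\]
Letting $k\to\infty$ and then $\varepsilon\to0$ gives a contradiction.
\end{proof}

\subsection{Densities and metric differentiability}
The next lemma follows from the density theorems in \cite[2.10.19]{Fed69}.

\begin{lemma}\label{lem:density}
Let $\kappa$ be a Radon measure on $X$. Then $\kappa(\overline B(x,r))=O(r^n)$ as $r\to0$ for $\mu$-almost every $x$. If $E$ is Borel and $\kappa(E)=0$, then $\kappa(\overline B(x,r))=o(r^n)$ for $\mu$-almost every $x\in E$.
\end{lemma}

\begin{thm}[\cite{Kirc94}]\label{thm:kirchheim}
Let $B\subset\R^n$ be Borel and $g\colon B\to X$ Lipschitz and injective. For almost every $y\in B$ there is a seminorm $s_y$, depending measurably on $y$, such that
\[
d(g(y'),g(y))=s_y(y'-y)+o(|y'-y|)\quad\text{as } B\ni y'\to y.
\]
Moreover, $\mu(g(E))=\int_E\omega_n|\{s_y\leq1\}|_n^{-1}\,dy$ for all Borel sets $E\subset B$.
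\end{thm}

\section{Preimages of lines}

For a map $f\colon X\to\R^n$ and a continuous function $\eta\geq0$ with compact support, let
\[
\eta^f(y)=\max\big(\{0\}\cup\eta(f^{-1}(y))\big).
\]
This function is upper semicontinuous and has compact support. All of our estimates rest on the following observation.

\begin{lemma}\label{lem:degree}
Let $f$ be sense-preserving, let $Q$ be the support of $\eta$, and let $f_k\colon Q\to\R^n$ converge uniformly to $f$. If $Q\cap f^{-1}(y)$ is finite, then for every $y'\in\R^n$,
\[
\eta^f(y)-\eta^f(y')\leq\liminf_{k\to\infty}\big|\eta\big(f_k^{-1}([y,y'])\big)\big|_1.
\]
\end{lemma}

\begin{proof}
Let $\eta^f(y')<t<\eta^f(y)$, with $t$ outside the finite set $\eta(f^{-1}(y))$, and put $W=\{\eta>t\}$. Then $y\in f(W)\setminus f(\partial W)$ and $y'\notin f(\overline W)$. Hence, for all large $k$,
\[
\deg(y,f_k,W)=\deg(y,f,W)\geq1\quad\text{and}\quad\deg(y',f_k,W)=0.
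\]
So $[y,y']$ meets $f_k(\partial W)$. Since $\eta=t$ on $\partial W$, we have $t\in\eta(f_k^{-1}([y,y']))$ for all large $k$. Fatou's lemma finishes the proof.
\end{proof}

Given a unit vector $e$, we write $L_z=z+\R e$ for $z\in e^\perp$.

\begin{proposition}\label{prop:coarea}
Let $f\in\Nloc(X,\R^n)$ be a branched covering. For every unit vector $e$ and every Borel function $G\colon X\to[0,\infty]$,
\begin{equation}\label{eq:coarea}
\int^*_{e^\perp}\int_{f^{-1}(L_z)}G\,d\hm^1\,dz\leq C\int_XG\rho^{n-1}\,d\mu.
\end{equation}
Moreover, $f$ maps $\mu$-null sets to Lebesgue null sets.
\end{proposition}

\begin{proof}
By outer regularity and countable subadditivity, it suffices to prove \eqref{eq:coarea} for $G=\chi_W$ with $W$ open and relatively compact. Take $f_k$ from Lemma \ref{lem:approx}, and fix a line $L$ and a compact set $K\subset W\cap f^{-1}(L)$.

Let $x\in K$ and $0<r<\dist(K,X\setminus W)$. Apply Lemma \ref{lem:degree} with $\eta=(r-d(x,\cdot))_+$, $y=f(x)$, and a point $y'\in L$ outside $f(\overline W)$. As $\eta$ is $1$-Lipschitz, we get
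\[
r\leq\liminf_{k\to\infty}\hm^1\big(\overline B(x,r)\cap f_k^{-1}(L)\big).
\]
Choose a maximal $3r$-separated subset of $K$, with $m$ points. The closed balls of radius $r$ about these points are disjoint, and the balls of radius $3r$ cover $K$. Thus
\[
\hm^1_{6r}(K)\leq6rm\leq6\liminf_{k\to\infty}\hm^1(W\cap f_k^{-1}(L)).
\]
Letting $r\to0$ and exhausting by compact sets, we obtain the same bound for $\hm^1(W\cap f^{-1}(L))$. Now apply Fatou's lemma, and \eqref{eq:eil} for the composition of $f_k$ with the projection onto $e^\perp$:
\[
\int^*_{e^\perp}\hm^1(W\cap f^{-1}(L_z))\,dz\leq C\liminf_{k\to\infty}\int_W(n\rho+e_k)^{n-1}\,d\mu\leq C\int_W\rho^{n-1}\,d\mu.
\]

For the last claim, let $y\in f(W)$. Since $f$ is discrete, some open set $W'\subset W$ satisfies $y\in f(W')\setminus f(\partial W')$. By stability of the degree, $y\in f_k(W)$ for all large $k$. Hence $|f(W)|_n\leq\liminf_k|f_k(W)|_n\leq C\int_W\rho^n\,d\mu$ by \eqref{eq:eil}. The claim follows by outer regularity.
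\end{proof}

\begin{corollary}\label{cor:lifts}
Let $f$ and $e$ be as above and let $U$ be a normal domain. For almost every line $L$ parallel to $e$, every lift in $U$ of a compact segment in $L\cap f(U)$ is rectifiable and good.
\end{corollary}

\begin{proof}
Choose $G\in L^n(X)$ with infinite integral on all rectifiable curves that are not good. By H\"older's inequality and \eqref{eq:coarea}, $1+G$ is $\hm^1$-integrable on $U\cap f^{-1}(L)$ for almost every $L$. Lifts of segments are injective, so their line integrals are integrals with respect to $\hm^1$ on their images.
\end{proof}

\section{Differentiation of branched coverings}\label{sec:diff}

In this section $f\in\Nloc(X,\R^n)$ is a branched covering. Let $U$ be a normal domain and $V=f(U)$. For $y\in V$ and a Lipschitz function $\psi$ on $X$, put
\[
\Phi(y)=U\cap f^{-1}(y)\quad\text{and}\quad\psi_*(y)=\max_{\Phi(y)}\psi.
\]
Since $f|_U$ is proper and open, $\Phi$ is continuous in the Hausdorff distance $d_H$, and $\psi_*$ is continuous. Suppose that all lifts $\gamma$ of $[y,y']$ in $U$ are rectifiable. Starting lifts from the points where the maxima are attained, we see that
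\begin{equation}\label{eq:lift}
|\psi_*(y)-\psi_*(y')|\leq\sup_\gamma\int_\gamma\Lip\psi\,ds.
\end{equation}
Fix a countable dense set $P\subset U$, and let $u_a(y)=\dist(a,\Phi(y))$ for $a\in P$. Then $u_a=-\psi_*$ for $\psi=-d(a,\cdot)$, and
\begin{equation}\label{eq:hausd}
d_H(\Phi(y),\Phi(y'))=\sup_{a\in P}|u_a(y)-u_a(y')|.
\end{equation}

\begin{lemma}\label{lem:lusin}
Up to a null set, $V$ is a countable union of Borel sets on which $\Phi$ is Lipschitz.
\end{lemma}

\begin{proof}
Define a finite measure on $\R^n$ by $\sigma(O)=\int_{U\cap f^{-1}(O)}\rho^{n-1}\,d\mu$. Let $O\subset V$ be open. By \eqref{eq:lift}, the variation of $u_a$ on $L\cap O$ is at most $\hm^1(U\cap f^{-1}(L\cap O))$ for almost every line $L$ in a given direction. So \eqref{eq:coarea} shows that $u_a\in BV(V)$ and $|Du_a|\leq C\sigma$. The standard pointwise estimate for continuous $BV$ functions on a ball gives
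\[
|u_a(y)-u_a(y')|\leq C|y-y'|\big(\mathcal M\sigma(y)+\mathcal M\sigma(y')\big),
\]
where $\mathcal M\sigma$ is the Hardy--Littlewood maximal function. By \eqref{eq:hausd}, $\Phi$ is Lipschitz on each set $V\cap\{\mathcal M\sigma\leq j\}$. Since $\mathcal M\sigma$ is finite almost everywhere, the claim follows.
\end{proof}

On $f(A(U))$ the map $\Phi$ is the inverse of $f|_{A(U)}$. By (B4) and Lemma \ref{lem:lusin}, we therefore find disjoint Borel sets $A_j\subset A(U_j)$ such that $g_j=(f|_{A_j})^{-1}$ is Lipschitz and the complement of $\bigcup_jA_j$ has null image.

Apply Theorem \ref{thm:kirchheim} to $g_j$. The set where $s_y$ is not a norm has $\mu$-null image under $g_j$, so it is Lebesgue null by the last claim of Proposition \ref{prop:coarea}. After removing sets with null image, we may thus assume that for each $x\in A_j$ there is a norm $\|\cdot\|_x$ with
\begin{equation}\label{eq:md}
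d(x',x)=\|f(x')-f(x)\|_x+o(|f(x')-f(x)|)\quad\text{as } A_j\ni x'\to x.
\end{equation}
We denote
\[
X'=\bigcup_jA_j\quad\text{and}\quad X_0=X\setminus X',\qquad\text{so that }\nu(X_0)=0.
\]
For $x\in X'$ let $B_x$ be the unit ball of $\|\cdot\|_x$. Let $\lambda(x)$ and $\Lambda(x)$ be the minimum and the maximum of $\|\cdot\|_x$ on the euclidean unit sphere.

Suppose that $\gamma$ and $f\circ\gamma$ are both absolutely continuous. Applying \eqref{eq:md} at density points of $\gamma^{-1}(A_j)$ gives
\begin{equation}\label{eq:speed}
|\gamma'|(t)=\|(f\circ\gamma)'(t)\|_{\gamma(t)}\quad\text{for almost every } t\in\gamma^{-1}(X').
\end{equation}

\begin{proposition}\label{prop:formulas}
We have $J_f=0$ almost everywhere in $X_0$. Almost everywhere in $X'$,
\[
J_f(x)=\frac{|B_x|_n}{\omega_n},\qquad\rho^u_f(x)=\frac1{\lambda(x)},\qquad\rho^l_f(x)=\frac1{\Lambda(x)}.
\]
\end{proposition}

\begin{proof}
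The claims on $J_f$ follow from $\nu(X_0)=0$ and the area formula in Theorem \ref{thm:kirchheim}.

Fix $j$ and a unit vector $e$. Let $L$ be a line parallel to $e$ as in Corollary \ref{cor:lifts}, applied to $U_j$. Let $\gamma$ be a lift in $U_j$ of a compact segment $I\subset L\cap f(U_j)$, parametrized by arclength. Because $A_j\subset A(U_j)$, this lift passes through $g_j(y)$ for every $y\in I\cap f(A_j)$. The derivative of $f\circ\gamma$ is parallel to $e$, so \eqref{eq:good} and \eqref{eq:speed} give
\begin{equation}\label{eq:dir}
\rho^l_f(x)\leq\|e\|_x^{-1}\leq\rho^u_f(x)
\end{equation}
at $x=\gamma(t)$ for almost every $t\in\gamma^{-1}(A_j)$. As $f\circ\gamma$ is absolutely continuous, \eqref{eq:dir} holds at $x=g_j(y)$ for almost every $y\in I\cap f(A_j)$. By Fubini's theorem and the Lipschitz property of $g_j$, it holds for $\mu$-almost every $x\in A_j$. Using a countable dense set of directions, we conclude that $\rho^l_f\leq1/\Lambda$ and $\rho^u_f\geq1/\lambda$ almost everywhere in $X'$.

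Conversely, by \eqref{eq:speed} every good curve parametrized by arclength satisfies $1/\Lambda\leq|(f\circ\gamma)'|\leq1/\lambda$ at almost all times spent in $X'$. So replacing $\rho^u_f$ by $1/\lambda$ on $X'$ gives a weak upper gradient. Likewise, $\chi_{X'}/\Lambda$, which is at most $\rho^u_f$ almost everywhere, is a weak lower gradient. The remaining inequalities follow from minimality and maximality.
\end{proof}

The set $B_x$ lies in the intersection of a ball of radius $1/\lambda$ and a slab of width $2/\Lambda$. It contains a double cone whose base has radius $1/\Lambda$ and whose apexes are at distance $1/\lambda$ from the base. Hence
\begin{equation}\label{eq:volume}
\frac{c_n}{n}\,\frac1{\lambda\Lambda^{n-1}}\leq\frac{|B_x|_n}{\omega_n}\leq c_n\,\frac1{\Lambda\lambda^{n-1}}.
\end{equation}

\begin{corollary}\label{cor:compare}
Almost everywhere in $X'$ we have $\rho^l_f>0$, $J_f>0$, and
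\[
c_n^{-1}K_f\leq C_f\leq nc_n^{-1}K_f^{n-1}.
\]
\end{corollary}

Thin cylinders and long double cones make \eqref{eq:volume} asymptotically sharp. The identity maps from the corresponding normed spaces to $\R^n$ show that the constants in Theorem \ref{thm:main} are optimal.

\begin{remark}\label{rmk:jac}
We have $J_f(x)=\lim_{r\to0}|f(\overline B(x,r))|_n/(\omega_nr^n)$ almost everywhere. On $X_0$ this follows from Lemma \ref{lem:density}. The same lemma gives $\nu(\overline B(x,r)\setminus A_j)=o(r^n)$ for almost every $x\in A_j$. If $f(x)$ is also a density point of $f(A_j)$, then \eqref{eq:md} gives $|f(\overline B(x,r)\cap A_j)|_n=(|B_x|_n+o(1))r^n$.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

If $f\in\FDA(X,\R^n)$, then $\rho=0$ almost everywhere in $X_0$, so $K_f=C_f=1$ there. Part (1) now follows from Corollary \ref{cor:compare}.

Under the assumptions of Part (2), there is $q\in(n-1,n]$ such that the measure
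\begin{equation}\label{eq:kappa}
\kappa=K_f^{q-1}\rho^{n-q}\mu
\end{equation}
is locally finite. Indeed, choose $q$ with $n(q-1)/q\leq p$ and use H\"older's inequality. If $f$ is locally Lipschitz, take $q=\min\{p+1,n\}$. By Corollary \ref{cor:compare}, Part (2) is therefore a consequence of the following result.

\begin{proposition}\label{prop:vanish}
Let $f\in\FDP(X,\R^n)$ be a branched covering such that $\kappa$ is locally finite for some $q\in(n-1,n]$. Then $\rho=0$ almost everywhere in $X_0$.
\end{proposition}

\subsection{Sobolev regularity of the inverse}
Let $f$ and $q$ be as in Proposition \ref{prop:vanish}. We keep the notation of Section \ref{sec:diff}.

\begin{lemma}\label{lem:sobolev}
Let $U$ be a normal domain and $\psi$ a Lipschitz function. Then $\psi_*\in W^{1,q}(V)$ and
\[
\int_V|\nabla\psi_*|^q\,dy\leq C\int_U(\Lip\psi)^q\,d\kappa.
\]
Moreover, $H=\sup_{a\in P}|\nabla u_a|$ belongs to $L^q(V)$.
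\end{lemma}

\begin{proof}
Let $h=(\rho^l_f)^{1-q}$, with $h=\infty$ where $\rho^l_f=0$. Since $f$ has finite distortion along paths, $h\rho^{n-1}\mu\leq\kappa$. Fix a coordinate direction $e$. By \eqref{eq:coarea} and Corollary \ref{cor:lifts}, for almost every line $L$ parallel to $e$ the function $h$ is $\hm^1$-integrable on $U\cap f^{-1}(L)$, and all lifts of segments in $L\cap V$ are good. For such $L$, define a finite measure without atoms on $L$ by
\[
\tau_L(I)=\int_{U\cap f^{-1}(I)}(\Lip\psi)^qh\,d\hm^1.
\]

If $\gamma$ is a lift of $I=[y,y']\subset L\cap V$, then $\rho^l_f>0$ almost everywhere on $\gamma$, and $\int_\gamma\rho^l_f\,ds\leq\ell(f\circ\gamma)=|y-y'|$. So \eqref{eq:lift} and H\"older's inequality give
\[
|\psi_*(y)-\psi_*(y')|^q\leq|y-y'|^{q-1}\tau_L([y,y']).
\]
Summing over disjoint intervals and using H\"older's inequality again, we see that $\psi_*$ is absolutely continuous on $L\cap V$. Also, $|\partial_e\psi_*|^q$ is almost everywhere bounded by the density of $\tau_L$. Integrating over the lines and applying \eqref{eq:coarea} proves the first claim. For the functions $u_a$ we can use a single measure $\tau_L$, with $\Lip\psi$ replaced by $1$. This proves the second claim.
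\end{proof}

\subsection{Vanishing upper gradient}
\begin{proof}[Proof of Proposition \ref{prop:vanish}]
By Lemma \ref{lem:density} there is a Borel set $E\subset X_0$ with $\mu(X_0\setminus E)=0$ such that
\begin{equation}\label{eq:dens}
\kappa(\overline B(x,r))=O(r^n)\quad\text{and}\quad\nu(\overline B(x,r))=o(r^n)\quad\text{for all } x\in E.
\end{equation}
Let $\gamma$ be a curve parametrized by arclength, and let $t$ be an interior parameter such that $x=\gamma(t)\in E$ and $w=(f\circ\gamma)'(t)$ exists. We claim that $w=0$. It then follows that $\rho\chi_{X\setminus E}$ is a weak upper gradient of $f$, which proves the proposition.

Suppose that $w\neq0$, and fix a normal domain $U$ containing $x$. For small $r$ the function $\psi=\min\{1,(2-d(x,\cdot)/r)_+\}$ has compact support in $U$. Extend $v=\psi_*$ by zero to $\R^n$. It is continuous, and Lemma \ref{lem:sobolev} and \eqref{eq:dens} give
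\[
\int_{\R^n}|\nabla v|^q\,dy=O(r^{n-q})\quad\text{and}\quad|\{v>0\}|_n=o(r^n).
\]
We have $v=1$ on the continuum $f(\gamma([t,t+r]))$. For small $r$, the projection of this continuum onto $\R w$ has length at least $|w|r/2$. By Fubini's theorem and Chebyshev's inequality, there is a hyperplane $\Pi\perp w$ meeting the continuum such that $v|_\Pi\in W^{1,q}(\Pi)$ and
\[
\int_\Pi|\nabla v|^q\,d\hm^{n-1}=O(r^{n-1-q}),\qquad\hm^{n-1}(\Pi\cap\{v>0\})=o(r^{n-1}).
\]
Since $q>n-1$, the Sobolev inequality \cite[Theorem 7.10]{GT01} in $\Pi$ gives, with $C_q$ depending on $n$ and $q$,
\[
1=\max_\Pi v^q\leq C_q\,\hm^{n-1}(\Pi\cap\{v>0\})^{\frac q{n-1}-1}\int_\Pi|\nabla v|^q\,d\hm^{n-1}=o(1).
\]
This is a contradiction for small $r$.
\end{proof}

\section{Quasiconformal factorization}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
Let $d_f(x,x')$ be the infimum of $\ell(f\circ\gamma)$ over curves $\gamma$ joining $x$ and $x'$. Let $Y=(X,d_f)$, let $v\colon X\to Y$ be the identity, and let $g=f\circ v^{-1}$.

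We first describe $Y$. Lifting radial segments shows that $d_f(x,x')=|f(x)-f(x')|$ for $x'\in U(x,r)$, while $d_f(x,x')\geq r$ for all other $x'$. By (B1) and connectedness, $d_f$ is a metric that induces the topology of $X$. By definition, $Y$ is a length space and $g$ preserves lengths. By (B3), $g$ is an isometry on each set $A(U)$, so (B4) gives $\hm^n_Y=\nu$.

If $x$ lies in a normal domain $U$ and $B(f(x),r)\subset V$, then the ball $B_Y(x,r)$ lies in $U$ and is mapped onto $B(f(x),r)$. Hence its measure is between $\omega_nr^n$ and $N\omega_nr^n$, where $N=\max N(\cdot,f,U)$. So $Y$ is locally Ahlfors $n$-regular.

The map $v$ has the same upper gradients and the same pull-back measure as $f$. Therefore Theorem \ref{thm:williams} gives $\Mod\Gamma\leq\|C_f\|_\infty\Mod v(\Gamma)$.

For the reverse inequality, we claim that almost every rectifiable curve $\gamma$ in $Y$, parametrized by arclength in $Y$, is absolutely continuous in $X$, with
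\begin{equation}\label{eq:invspeed}
\lambda(\gamma(t))\leq|\gamma'|_X(t)\leq\Lambda(\gamma(t))\quad\text{for almost every } t.
\end{equation}
It suffices to consider curves in one normal domain $U$. By Theorem \ref{thm:main}, $K_f$ is bounded, so Lemma \ref{lem:sobolev} applies with $q=n$. Each $u_a$ is continuous and has $H\in L^n(V)$ as a weak upper gradient. By \eqref{eq:hausd}, there is $G\in L^n(V)$ with $G\geq H$ such that
\[
d_H(\Phi(y),\Phi(y'))\leq\int_\beta G\,ds
\]
for every rectifiable curve $\beta$ in $V$ joining $y$ and $y'$. Since $G\circ f\in L^n(U,\nu)$, the function $G$ is integrable on $\beta=f\circ\gamma$ for almost every $\gamma$ in $Y$.

For such $\gamma$ and $s<t$, put $\delta=\int_s^tG(\beta(\tau))\,d\tau$. The connected set $\gamma([s,t])$ is covered by the closed $d$-balls of radius $\delta$ about the at most $N$ points of $\Phi(\beta(s))$. Thus $d(\gamma(s),\gamma(t))\leq2N\delta$, and $\gamma$ is absolutely continuous in $X$. As $\nu(X_0)=0$, almost every curve in $Y$ spends zero time in $X_0$. Now \eqref{eq:invspeed} follows from \eqref{eq:speed}.

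Let $\varrho$ be admissible for $\Gamma$ in $X$. By the claim, $\varrho\Lambda\chi_{X'}$ is admissible for almost every curve of $v(\Gamma)$. By Propositions \ref{prop:coarea} and \ref{prop:formulas} and by \eqref{eq:volume},
\[
\Mod v(\Gamma)\leq\int_{X'}\varrho^n\Lambda^nJ_f\,d\mu\leq c_n\|K_f\|_\infty^{n-1}\int_X\varrho^n\,d\mu.
\]
So $v$ is geometrically quasiconformal.

Finally, let $\varrho$ be admissible for $v(\Gamma)$ in $Y$. The function $y\mapsto\sup\varrho(f^{-1}(y))$, extended by zero, is Borel by (B4) and admissible for $f(\Gamma)$. By \eqref{eq:change}, $\Mod f(\Gamma)\leq\Mod v(\Gamma)$, and Poletsky's inequality follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qc}]
Theorem \ref{thm:main} gives the equivalence of (1) and (2), and Theorem \ref{thm:williams} that of (1) and (3). Condition (4) implies (3). Conversely, (1) and (3) together with Poletsky's inequality imply (4).

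Condition (4) passes to $f^{-1}$, and then so do (3) and, by Theorem \ref{thm:williams}, (1). For a homeomorphism, the space $Y$ above is $f(X)$ with its inner metric. So \eqref{eq:invspeed} shows that $\Lambda\circ f^{-1}$ is a weak upper gradient of $f^{-1}$, and that $\min\{\lambda\circ f^{-1},\rho^u_{f^{-1}}\}$ is a weak lower gradient. Thus $f^{-1}$ satisfies (2), with $K_{f^{-1}}\leq K_f\circ f^{-1}$ almost everywhere.
\end{proof}

\section{Openness and discreteness}

Throughout this section $f\in\FDA(X,\R^n)$ and $C_f\in\Lloc^{n-1}(X)$. We do not assume that $f$ is discrete or open. Since $\nu$ is locally finite, almost every fiber is finite in each compact set.

Let $s=\rho^{n-1}/J_f$ where $J_f>0$ and $s=0$ elsewhere. We also set $s=0$ on a $\mu$-null Borel set that carries the singular part of $\nu$. Then
\begin{equation}\label{eq:s}
s\,\nu=\rho^{n-1}\mu\quad\text{and}\quad s^n\nu\leq C_f^{n-1}\mu.
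\end{equation}

\subsection{Push-forward of Lipschitz functions}
\begin{lemma}\label{lem:push}
If $\eta\geq0$ is Lipschitz with compact support, then $\eta^f\in W^{1,n}(\R^n)$, and for almost every $y$,
\begin{equation}\label{eq:push}
|\nabla\eta^f(y)|\leq C\max_{x\in f^{-1}(y)}s(x)\Lip\eta(x),
\end{equation}
where $\max\emptyset=0$.
\end{lemma}

\begin{proof}
We first prove the estimate with a sum in place of the maximum. Let $Q$ be the support of $\eta$, and take $f_k$ from Lemma \ref{lem:approx} on a neighborhood of $Q$. Fix a coordinate direction $e$ and an open set $O\subset\R^n$. For almost every line $L$ parallel to $e$, almost every point of $L$ has finitely many preimages in $Q$, and all the sets $Q\cap f_k^{-1}(L)$ have finite length.

Apply Lemma \ref{lem:degree}, in both directions, to non-overlapping segments in $L\cap O$ whose endpoints have finitely many preimages in $Q$. Together with \eqref{eq:eil} for $k=m=1$, this bounds the essential variation of $\eta^f$ on $L\cap O$ by
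\[
C\liminf_{k\to\infty}\int_{Q\cap f_k^{-1}(L\cap O)}\Lip\eta\,d\hm^1.
\]
We integrate over the lines and use Fatou's lemma and \eqref{eq:eil}. By the slicing characterization of $BV$ \cite[Section 3.11]{AFP00}, $\eta^f\in BV(\R^n)$ and
\[
|D\eta^f|(O)\leq C\int_{f^{-1}(\overline O)}\rho^{n-1}\Lip\eta\,d\mu=C\int_{\overline O}\sum_{x\in f^{-1}(y)}s(x)\Lip\eta(x)\,dy.
\]
Here we used the uniform convergence of $f_k$, and then \eqref{eq:s} and \eqref{eq:change}. Taking $O$ to be a ball, we see that $\eta^f\in W^{1,1}(\R^n)$ and
\begin{equation}\label{eq:sum}
|\nabla\eta^f(y)|\leq C\sum_{x\in f^{-1}(y)}s(x)\Lip\eta(x)\quad\text{for almost every } y.
\end{equation}

Next choose countably many compactly supported Lipschitz functions $\chi_i\colon X\to[0,1]$ such that, for every $x$ and every neighborhood of $x$, some $\chi_i$ is supported in the neighborhood and equals $1$ near $x$. Put $v=\eta^f$ and $v_i=(\chi_i\eta)^f\leq v$. Almost every $y$ has the following properties:
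\begin{itemize}
\item $Q\cap f^{-1}(y)$ is finite, and \eqref{eq:sum} holds for every $v_i$;
\item $\nabla v(y)=\nabla v_i(y)$ for every $i$ with $v(y)=v_i(y)$;
\item $\nabla v(y)=0$ if $v(y)=0$.
\end{itemize}
If $v(y)>0$, pick $x\in f^{-1}(y)$ with $\eta(x)=v(y)$. Pick $\chi_i$ that equals $1$ near $x$ and whose support contains no other point of $Q\cap f^{-1}(y)$. Then $v_i(y)=v(y)$, and \eqref{eq:sum} for $v_i$ gives \eqref{eq:push}. Finally, $\nabla\eta^f\in L^n$ by \eqref{eq:push}, \eqref{eq:change} and \eqref{eq:s}.
\end{proof}

Since $\eta^f$ is controlled only almost everywhere, we need to know that images of open sets meet spheres in sets of positive measure. We write $S_r=S(0,r)$.

\begin{lemma}\label{lem:spheres}
Almost every $r>0$ has the following property: if $W\subset X$ is open and $f(W)$ meets $S_r$, then $\hm^{n-1}(f(W)\cap S_r)>0$.
\end{lemma}

\begin{proof}
It suffices to treat one connected set $W$ from a countable basis. Let $R$ be the Borel set of radii $r\in|f|(W)$ with $\hm^{n-1}(f(W)\cap S_r)=0$. The set $W\cap|f|^{-1}(R)$ has null image. Hence $J_f$, and therefore $\rho$, vanishes almost everywhere on it.

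Put $\varphi(t)=|R\cap[0,t]|_1$. By the chain rule along good curves, $\rho\,\chi_R(|f|)$ is a weak upper gradient of $\varphi\circ|f|$, and it vanishes almost everywhere in $W$. By Lemma \ref{lem:const}, $\varphi$ is constant on the interval $|f|(W)$. So $|R|_1=0$.
\end{proof}

\subsection{Multiplicity near a non-degenerate fiber}
\begin{proposition}\label{prop:growth}
Suppose that $f$ is non-constant and that $f^{-1}(y_0)$ contains a non-degenerate continuum. Then there are a compact set $E\subset X$ and $r_0>0$ such that
\[
\int_0^{r_0}\frac{dr}{r\,(1+\overline N(y_0,r,E))^{n-1}}<\infty.
\]
\end{proposition}

\begin{proof}
We may assume that $y_0=0$. The closure of the union of all non-degenerate continua in $f^{-1}(0)$ is a non-empty proper subset of $X$, so it has a boundary point. Let $D$ be a closed coordinate ball centered at this point. Then $D$ contains a non-degenerate continuum $F_0\subset f^{-1}(0)$, and $f$ does not vanish identically in the interior of $D$. So $D$ also contains an arc $F_1$ on which $|f|>r_0$ for some $r_0>0$.

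For $0<r<r_0$, the compact set $D\cap f^{-1}(S_r)$ separates $F_0$ from $F_1$ in $D$. By the Phragm\'en--Brouwer property \cite[II.4]{Wil49}, it contains a continuum $T_r$ that also separates them. There is $\delta>0$, independent of $r$, with $\diam T_r\geq\delta$. Indeed, a sufficiently small euclidean ball in the chart does not disconnect $D$ and contains neither $F_0$ nor $F_1$, so it cannot contain $T_r$. Decreasing $\delta$, we may assume that the closed $\delta$-neighborhood $E$ of $D$ is compact.

Consider the countable family of functions $\eta=(1-8m\,d(b,\cdot)/\delta)_+$, where $m\geq1$ is an integer and $b$ runs over a countable dense subset of $D$. We use Lemma \ref{lem:push} and the Sobolev embedding on spheres. For almost every $r$ and every $\eta$ in the family, they show that \eqref{eq:push} holds almost everywhere on $S_r$, and that $\eta^f$ agrees almost everywhere on $S_r$ with a continuous function $v$ satisfying
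\begin{equation}\label{eq:osc}
(\osc_{S_r}v)^n\leq Cr\int_{S_r}|\nabla\eta^f|^n\,d\hm^{n-1}.
\end{equation}
Fix such an $r<r_0$ for which Lemma \ref{lem:spheres} holds and $\overline N=\overline N(0,r,E)$ is finite. Let $m=2(\lfloor\overline N\rfloor+1)$.

Since $T_r$ is connected, it contains points $x_1,\dots,x_m$ at mutual distances at least $\delta/(2m)$. Choose centers $b_j$ with $d(b_j,x_j)<\delta/(16m)$. The corresponding functions $\eta_j$ have disjoint supports in $E$, they are $(8m/\delta)$-Lipschitz, and $\eta_j>1/2$ near $x_j$. By Lemma \ref{lem:spheres}, each of the associated continuous functions $v_j$ exceeds $1/2$ somewhere on $S_r$.

On the other hand, $N(y,f,E)\leq\overline N<m/2$ on a subset of $S_r$ of positive measure. Choose $y$ in this subset with $v_j(y)=\eta_j^f(y)$ for all $j$. As the supports are disjoint, at least $m/2$ of the functions $v_j$ vanish at $y$, and so have oscillation at least $1/2$. We sum \eqref{eq:osc} over $j$, and use \eqref{eq:push} and once more the disjointness of the supports:
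\[
m\leq Cr\Big(\frac m\delta\Big)^n\int_{S_r}\sum_{x\in E\cap f^{-1}(y)}s(x)^n\,d\hm^{n-1}(y).
\]
Divide by $rm^n$ and integrate over $r$. By \eqref{eq:change} and \eqref{eq:s},
\[
\delta^n\int_0^{r_0}\frac{dr}{r\,(1+\overline N(0,r,E))^{n-1}}\leq C\int_EC_f^{n-1}\,d\mu<\infty.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resh}]
A branched covering has locally bounded multiplicity, so it satisfies \eqref{eq:growth}. Conversely, \eqref{eq:growth} makes the integral in Proposition \ref{prop:growth} diverge. Then no fiber contains a non-degenerate continuum, and the Titus--Young theorem applies.

For the last claim, let $Z$ be the union of the non-degenerate components of all fibers. Almost every fiber is countable, so $|f(Z)|_n=0$. Let $x\notin Z$. Then $x$ has a compact relatively open neighborhood in its fiber, so there is a relatively compact open set $W\ni x$ with $f(x)\notin f(\partial W)$. Let $V$ be a ball about $f(x)$ that misses $f(\partial W)$. If $y\in V$ has finitely many preimages in $W$, then each of them contributes at least $1$ to the degree. Thus
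\begin{equation}\label{eq:degbound}
N(y,f,W)\leq\deg(f(x),f,W)\quad\text{for almost every } y\in V.
\end{equation}
On the $x$-component of $W\cap f^{-1}(V)$, the map $f$ is therefore non-constant and satisfies \eqref{eq:growth}. By the first part it is discrete and open there. In particular, this neighborhood of $x$ misses $Z$, so $Z$ is closed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:proper}]
Let $V$ be a small ball in $\Omega$ and $W$ a component of $f^{-1}(V)$. By properness, $W$ is relatively compact and $f(\partial W)\cap V=\emptyset$. So $f$ maps $W$ onto $V$ with positive degree, and \eqref{eq:degbound} holds. Theorem \ref{thm:resh}, applied in stereographic coordinates if $\Omega=\Sp^n$, shows that $f|_W$ is discrete and open. Hence $f$ is a branched covering.

If the degree is one, then every fiber is a single point and $f$ is a homeomorphism. By Corollary \ref{cor:qc}, $f^{-1}$ is analytically quasiconformal locally, with a uniform constant, and hence globally. Now apply Theorem \ref{thm:williams} to $f$ and $f^{-1}$.
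\end{proof}

\section{Examples}

\subsection{Failure of Reshetnyak's theorem}
The map below is a variant of Zorich's exponential map, see \cite[I.3]{Ric93}. We define it on a hypersurface which is folded so that an end of its natural domain closes up along a segment.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We may assume that $\frac1{n-1}<a\leq1$. We need a Lipschitz map $\zeta\colon\R\times\Sp^{n-2}\to\Sp^{n-1}$ that is periodic in the first variable, has bounded multiplicity on each period, and has Jacobian bounded below by a positive constant almost everywhere. Alexander's construction \cite{Ale20} provides one. Take the barycentric subdivision of a smooth triangulation of $\Sp^1\times\Sp^{n-2}$, and label each vertex by the dimension of the simplex it comes from. Map each top simplex affinely, respecting the labels, onto one of the two halves of a doubled $(n-1)$-simplex, choosing the half so that orientation is preserved. The doubled simplex is bi-Lipschitz equivalent to $\Sp^{n-1}$.

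Let $D=(-1,1)\times B^{n-1}(0,1)$, with points $(\xi,z)$ and axis $I=\{z=0\}$. On $D\setminus I$ we use the coordinates
\[
t=|z|^{-1/a},\qquad\sigma=\xi/|z|,\qquad\theta=z/|z|.
\]
They range over $t>1$, $|\sigma|<t^a$, $\theta\in\Sp^{n-2}$. Define
\[
w=\int_t^\infty(-1)^{\lfloor\tau\rfloor}\tau^{-a}\,d\tau\quad\text{and}\quad F=e^{-t}\zeta(\sigma,\theta)\qquad\text{on } D\setminus I,
\]
and let $w=0$ and $F=0$ on $I$. Both are continuous on $D$. Let $X\subset\R^{n+1}$ be the graph of $w$, with the euclidean distance, and let $f$ be the projection $X\to D$ followed by $F$.

Away from the axis, $X$ is a piecewise smooth, locally Lipschitz graph. Since $\xi=t^{-a}\sigma$ and $|z|=t^{-a}$, its length element is
\[
d\xi^2+|dz|^2+dw^2=t^{-2a}\big((d\sigma-a\xi t^{a-1}dt)^2+|d\theta|^2+(1+a^2t^{-2})\,dt^2\big).
\]
As $|a\xi t^{a-1}|\leq1$, this is uniformly comparable to $t^{-2a}(dt^2+d\sigma^2+|d\theta|^2)$. The axis has measure zero, so $\hm^n(X)$ is comparable to $\int_1^\infty t^{-an}t^a\,dt$. This integral is finite because $a(n-1)>1$.

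In the coordinates $(t,\sigma,\theta)$, all singular values of $DF$ are comparable to $e^{-t}$ almost everywhere. It follows that $\rho^u_f$ is at most a constant times $e^{-t}t^a$, while $J_f$ is comparable to $(e^{-t}t^a)^n$. In the coordinates $(\xi,z)$, the derivative of $F$ is at most a constant times $e^{-t}t^2$. So $F$ and $f$ are Lipschitz.

The Jacobian determinant of $F$ is almost everywhere non-zero and of one sign, and we orient $D$ so that it is positive. Let $W$ be open and relatively compact, let $y\in F(W)\setminus F(\partial W)$, and let $V$ be a ball about $y$ that misses $F(\partial W)$. Then
\[
\deg(y,F,W)\,|V|_n=\int_{W\cap F^{-1}(V)}\det DF>0.
\]
So $f$ is sense-preserving.

If $|y|=e^{-t}$ with $t>1$, then the preimages of $y$ lie in $O(t^a)$ periods of $\zeta$. This gives the multiplicity bound, and in particular $\nu_f(X)<\infty$. Hence $f$ is quasiregular. Finally, $f^{-1}(0)$ is the segment $I\times\{0\}$.
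\end{proof}

\subsection{Integrability of the distortion along paths}
\begin{proposition}\label{prop:ex}
For $n\geq3$ there are a metric $n$-manifold $X$ and a $1$-Lipschitz homeomorphism $f\in\FDP(X,\R^n)$ onto a domain such that $K_f\in L^p(X)$ for all $0<p<n-2$, but $f\notin\FDA(X,\R^n)$.
\end{proposition}

\begin{proof}
Let $m=n-1$. Starting from $[-1,1]^m$, give each cube $2^m$ children, concentric with its dyadic subcubes and with $1/8$ of its side length. Let $\mathcal C$ be the resulting Cantor set, which has measure zero. For a cube $Q$ of generation $k\geq1$, the function $\varphi_Q=2^{-k}(1-8^k\dist(\cdot,Q))_+$ is $4^k$-Lipschitz, and it is locally constant outside the frame $2Q\setminus\operatorname{int}Q$. The frames are pairwise disjoint.

The map $w=(\varphi_Q)_Q\colon\R^m\to\ell^\infty$ is continuous. Let $X=(-2,2)^m\times(0,1)$ with
\[
d((z,t),(z',t'))^2=|z-z'|^2+|t-t'|^2+\|w(z)-w(z')\|_\infty^2,
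\]
and let $f\colon X\to\R^n$ be the inclusion.

Over a frame of generation $k$, the space $X$ is locally the graph of a $4^k$-Lipschitz real function. There $\rho^l_f>0$ wherever $\rho^u_f>0$, up to a null set, and both $K_f$ and the volume element are at most $2\cdot4^k$. Over points outside the frames and $\mathcal C$, the map $f$ is a local isometry. For $p\geq0$, the integral of $K_f^p$ over all frames is thus at most a constant times
\[
\sum_k2^{mk}\,8^{-mk}\,4^{k(p+1)}=\sum_k4^{k(p+1-m)}.
\]
This is finite for $p<n-2$, and in particular for $p=0$.

It remains to consider $X_1=\mathcal C\times(0,1)$. If $z,z'\in\mathcal C$ are first separated in generation $k$, then $\|w(z)-w(z')\|_\infty=2^{-k}$ and $|z-z'|\leq C8^{-k}$. So $w(\mathcal C)$ is an Ahlfors $m$-regular ultrametric space. Consequently $\mu|_{X_1}$ is comparable to the product of the uniform probability measure on $\mathcal C$ and Lebesgue measure. In particular, $0<\mu(X_1)<\infty$. By Fubini's theorem, almost every vertical segment in $X_1$ is good. Therefore $\rho^u_f=1$ almost everywhere in $X_1$.

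Let $\gamma=(z,t)$ be a curve parametrized by arclength, and let $\tau$ be a density point of $\gamma^{-1}(X_1)$. A nearby parameter $\tau'\in\gamma^{-1}(X_1)$ can be joined to $\tau$ by a chain in this set with steps of size $o(|\tau-\tau'|)$. By the ultrametric inequality, the increments of $w\circ z$, and hence of $z$, between $\tau$ and $\tau'$ are $o(|\tau-\tau'|)$. Thus $|(f\circ\gamma)'|=1$ almost everywhere in $\gamma^{-1}(X_1)$, and so $\rho^l_f=1$ almost everywhere in $X_1$.

We conclude that $f\in\FDP(X,\R^n)$, with $K_f=1$ on $X_1$ and $K_f\in L^p(X)$ for $p<n-2$. But $|f(X_1)|_n=0$, so $J_f=0$ almost everywhere in $X_1$, where $\rho^u_f=1$. Hence $f\notin\FDA(X,\R^n)$.
\end{proof}

\end{document}
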